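\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Li}{\operatorname{Li}}

\begin{document}

\title[$G$-functions with denominators $\operatorname{lcm}(1,\dots,n)^2$]{Determination of the $G$-functions on the thrice-punctured line with denominators $\operatorname{lcm}(1,\dots,n)^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all power series whose $n$-th coefficient has denominator dividing $\operatorname{lcm}(1,\dots,n)^2$ and which continue analytically along every path in $\C\setminus\{0,1\}$. They are generated over $\Q[x,1/x,1/(1-x)]$ by five explicit functions, as conjectured by Calegari, Dimitrov and Tang.
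We bound a Hermite--Pad\'e determinant from above by expanding its columns at a cusp of $\Gamma(2)$. We bound it from below by showing that non-integral local exponents and non-zero $p$-curvatures force it to be divisible by large prime powers. Only extensions of rank one survive this comparison, and we exclude them with the help of congruences of Lucas type.
\end{abstract}

\maketitle

\section{Introduction}

Put $d_n=\operatorname{lcm}(1,\dots,n)$ for $n\ge1$ and $d_n=1$ for $n\le 0$. We write
\[
R=\Q[x,1/x,1/(1-x)],\qquad \partial=d/dx,\qquad L=\log(1-x),
\]
and $v_p$ denotes the $p$-adic valuation.

\begin{definition}\label{def:H}
Let $\HH$ be the set of Laurent series $f=\sum a_nx^n\in\Q(\!(x)\!)$ with the following properties.
\begin{enumerate}
\item There are integers $A\ge1$ and $c\ge0$ such that $A\,d_{n+c}^{\,2}\,a_n\in\Z$ for all $n$.
\item The series converges in a punctured neighborhood of $0$ and continues analytically along every path in $\C\setminus\{0,1\}$.
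\end{enumerate}
\end{definition}

The set $\HH$ is an $R$-module containing $1$, $L$, $L^2$ and $\Li_2=\sum_{n\ge1}x^n/n^2$. In their work on the linear independence of $1$, $\zeta(2)$ and $L(2,\chi_{-3})$, Calegari, Dimitrov and Tang \cite{CDT} found a fifth element,
\begin{equation}\label{eq:J}
J=\frac{F}{\sqrt{1-x}}=-x-x^2-\frac{17}{18}x^3-\cdots,\qquad F=\int_0^x\frac{\log(1-t)}{t\sqrt{1-t}}\,dt .
\end{equation}
Neither $F$ nor $(1-x)^{-1/2}$ satisfies condition (1) at the prime $2$. Their product does, because the expansion of $\arcsin z/\sqrt{1-z^2}$ gives
\begin{equation}\label{eq:Jseries}
J=\frac{x}{x-1}\sum_{n\ge0}\frac{1}{(2n+1)^2\binom{2n}{n}}\Bigl(\frac{x^2}{x-1}\Bigr)^n ,
\end{equation}
and $(2n+1)\binom{2n}n$ divides $d_{2n+1}$.

It is proved in \cite[\S\S2.7--2.8]{CDT} that the denominators $d_n$ allow only $1$ and $L$, and that the denominators $d_nd_{\lfloor n/2\rfloor}$ allow only $1$, $L$ and $L^2$. For the denominators $d_n^2$, the arithmetic holonomy bound of that paper shows that $\HH$ has finite rank, but it does not reach the value $5$. (See \cite{Litt} for a survey of the method.) Conjecture 2.8.1 of \cite{CDT} predicts that there are no further functions. We prove this conjecture.

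\begin{theorem}\label{thm:main}
We have
\[
\HH=R\oplus RL\oplus RL^2\oplus R\Li_2\oplus RJ .
\]
\end{theorem}

An example shows what a proof must overcome. Put $H_n=\sum_{k=1}^n1/k$. The series
\begin{equation}\label{eq:example}
\sum_{n\ge0}\frac{H_n}{2n+1}\,x^n
\end{equation}
satisfies condition (2). It also satisfies condition (1) if $2^{\ell-1}\equiv1\pmod{\ell^2}$ for all large primes $\ell$. Thus Theorem \ref{thm:main} implies that there are infinitely many non-Wieferich primes; see Corollary \ref{cor:wief}.

Our starting point is taken from \cite{CDT} and from Bost and Charles \cite{BC}. We compare the size and the denominator of a determinant formed from the series $x^jf_i$ with $f_i\in\HH$, using the modular function $\lambda$ and the involution $x\mapsto x/(x-1)$. The additional idea is to make the differential equation of a hypothetical new function contribute to the estimate. The operators $\partial^k/k!$ preserve integrality of power series, whereas their matrices on a connection have large denominators unless the connection is very special. The same contrast underlies the Chudnovskys' theorem on $G$-functions \cite{Chud}. Here it makes the determinant highly divisible, by enough to exclude all simple constituents of rank greater than one.

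Section \ref{sec:module} describes $\HH$ as a connection and introduces the determinant $\Delta_D$. Section \ref{sec:arch} bounds its absolute value, and Section \ref{sec:padic} bounds its valuations. Section \ref{sec:rankone} treats extensions of rank one, and Section \ref{sec:proof} completes the proof. Section \ref{sec:further} contains a consequence and a question. The numerical values we use are listed in the appendix.

\section{$\HH$ as a module with connection}\label{sec:module}

We use four known results.

\begin{enumerate}
\item[(K1)] (\cite[Thm.~2.5.1]{CDT}) Let $\varphi$ be holomorphic on the closed unit disc, with $\varphi(0)=0$ and $|\varphi'(0)|>e^{2b}$. The series $f=\sum a_nx^n$ such that $d_{\lfloor bn\rfloor}^2a_n\in\Z$ and $f\circ\varphi$ is holomorphic on the disc span a finite-dimensional space over $\Q(x)$.
\item[(K2)] (Chudnovsky, Katz; see \cite{DGS}) The minimal differential operator of a $G$-function has only regular singularities, with rational exponents.
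\item[(K3)] (Shidlovskii's lemma \cite[Ch.~3]{Shid}) Suppose that $f_1,\dots,f_m$ are holomorphic at $0$, are linearly independent over $\C(x)$, and satisfy a first-order linear system over $\C(x)$. Then a non-zero sum $\sum P_if_i$ with $\deg P_i<D$ vanishes at $0$ to order at most $mD+O(1)$.
\item[(K4)] (\cite[\S6]{Katz}, \cite[\S4]{BH}) Consider an irreducible Gauss hypergeometric equation with parameters in $N^{-1}\Z$. For large primes $\ell$, the vanishing of its $\ell$-curvature is an interlacing condition which depends only on $\pm\ell \bmod N$. If this condition holds for all classes prime to $N$, the monodromy group is finite.
\end{enumerate}

By a \emph{connection} we mean a finitely generated $R$-module with a compatible action of $\partial$. Such a module has no torsion and is therefore free.

The module $\HH$ is stable under $\partial$ and under the substitution $\sigma:x\mapsto x/(x-1)$. Let $\HH_0$ be the $R$-span of
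\[
(f_1,\dots,f_5)=(1,L,L^2,\Li_2,J).
\]
The first four functions are well known to be independent over $\C(x)$. The fifth is independent of them, since $F(1)\ne0$ gives it a square-root singularity at $x=1$. The module $\HH_0$ is stable under $\partial$. It is also stable under $\sigma$, because
\[
\sigma L=-L,\qquad \sigma\Li_2=-\Li_2-L^2/2,\qquad \sigma J=(x-1)J .
\]

Let $q=e^{\pi i\tau}$, let $\theta_2,\theta_3,\theta_4$ be the Jacobi theta constants, and let $\lambda=\theta_2^4/\theta_3^4=16q+O(q^2)$. For a power series $f\in\HH$, condition (2) shows that $f(\lambda)$ is holomorphic on $|q|<1$.

\begin{lemma}\label{lem:conn}
$\HH$ is a connection with regular singularities and rational exponents.
\end{lemma}

\begin{proof}
Apply (K1) with $b=1.1$ and with $\varphi(z)$ the value of $\lambda$ at $q=0.9z$. It follows that $\HH\otimes_R\Q(x)$ has finite dimension. Hence the elements of $\HH$ are $G$-functions up to powers of $x$, and (K2) applies to them.

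It remains to prove finite generation. Let $\mathbf f$ be a column vector of elements of $\HH$ forming a basis over $\Q(x)$, and write $\partial\mathbf f=M\mathbf f$. The branches of $\mathbf f$ span the whole solution space. Indeed, by regularity, a proper monodromy-invariant subspace containing them would give a linear relation over $\C(x)$ among the entries of $\mathbf f$.

Near any $x_0\ne0,1$ we can therefore form a holomorphic matrix $Y$ of branches with $\det Y\not\equiv0$. Moreover, $\det Y(x_0)\neq0$ unless $x_0$ is a pole of $M$. If $\mathbf r$ is a row of rational functions with $\mathbf r\mathbf f\in\HH$, then $\mathbf rY$ is holomorphic. So the poles of $\mathbf r$ outside $\{0,1,\infty\}$ are bounded by a fixed divisor.
\end{proof}

Let $\NN$ be a connection with $\HH_0\subset\NN\subset\HH$. Let $m$ be its rank, and put $W=\NN/\HH_0$. We call an $R$-basis $f_1,\dots,f_m$ of $\NN$ \emph{admissible} if it begins with the five functions above, consists of power series, and has a $\Q[x]$-span which is stable under $\delta=x(1-x)\partial$.

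Admissible bases exist. Extend $W$ to a vector bundle with logarithmic connection on $\mathbb P^1_\Q$ and split this bundle into line bundles. Lift the resulting basis over $\Q[x]$ to $\NN$, and multiply the lifts by a large power of $x(1-x)$. We call a basis obtained in this way \emph{split}. For a split basis there are integers $t_i\ge0$ such that the images of $x^{t_i}f_i$ $(i>5)$ span a lattice of $W$ at $\infty$ which is stable under $x\partial$.

Fix an admissible basis. Let $V_D$ be the $\Q$-span of the $mD$ series $x^jf_i$ with $0\le j<D$. Its non-zero elements have exactly $mD$ distinct orders of vanishing $n_0<n_1<\cdots$, and (K3) gives $n_k=k+O(1)$. We define
\[
\Delta_D=\det\bigl([x^{n_k}]\,x^jf_i\bigr)_{k,(i,j)}\in\Q^\times .
\]
From now on $D$ tends to infinity through multiples of $100$, and implied constants may depend on the basis.

\section{$\Delta_D$ as a determinant of Fourier coefficients}\label{sec:arch}

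Write $y=\Im\tau$ and $w(\tau)=y|\theta_3(\tau)|^4$. Let $\mu$ be the hyperbolic measure on $Y(2)=\Gamma(2)\backslash\mathfrak H$, divided by its total mass $2\pi$. We put
\begin{gather*}
G(\tau,\tau')=\log\bigl(|\lambda(\tau)-\lambda(\tau')|\,w(\tau)w(\tau')\bigr),\\
c_0=2\gamma-2\frac{\zeta'(2)}{\zeta(2)}-\frac23\log2-1=0.832255\ldots,
\end{gather*}
where $\gamma$ is Euler's constant. The evaluation of $c_0$ below is a form of the self-intersection formula of Bost and K\"uhn \cite{Kuhn}.

\begin{lemma}\label{lem:energy}
For points $\tau_1,\dots,\tau_K$ in a fixed compact subset of $Y(2)$, we have
\[
\sum_{i<j}G(\tau_i,\tau_j)\le(c_0/2+o(1))K^2\qquad(K\to\infty).
\]
\end{lemma}

\begin{proof}
The function $G$ is the logarithm of the chordal distance plus $u(\tau)+u(\tau')$, where $u=\log(w\sqrt{1+|\lambda|^2})$. At height $Y$ in any cusp we have $u=O(\log Y)$. The mean $\int G(\tau,\tau')\,d\mu(\tau')$ has Laplacian $y^{-2}-y^{-2}=0$ and is at most $u(\tau)+O(1)$. It thus extends to a subharmonic function on the sphere and is constant.

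To compute the constant, average $\tau$ over the horocycle $y=T\ge1$. Let $Y'$ be the height of $\tau'$ in the cusp $\lambda=0$. By Jensen's formula, the average of $G$ is
\[
\log T+\log(y'|\theta_2(\tau')|^4)+\pi\max(Y'-T,0).
\]
The region $Y'>T$ has measure $1/(\pi T)$, and the last two terms contribute $-1+o(1)$ there. In the remaining integral we may truncate the other two cusps at height $T$, with error $o(1)$, and then average over $SL_2(\Z)/\Gamma(2)$. As $\theta_2\theta_3\theta_4=2\eta^3$, this replaces $\log(y|\theta_2|^4)$ by $\frac43\log2+\log(y|\eta|^4)$.

Kronecker's limit formula for the Eisenstein series of $SL_2(\Z)$ reads
\[
\frac\pi3E(\tau,s)=\frac1{s-1}+2\gamma-2\log2-2\frac{\zeta'(2)}{\zeta(2)}-\log(y|\eta|^4)+O(s-1).
\]
Let $y^s+\phi(s)y^{1-s}$ be the constant Fourier term of $E$. The hyperbolic integral of $E$ over the fundamental domain truncated at height $T$ is $T^{s-1}/(s-1)-\phi(s)T^{-s}/s$. Comparing constant terms at $s=1$, we find that the truncated mean of $\log(y|\eta|^4)$ is
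\[
2\gamma-2\log2-2\zeta'(2)/\zeta(2)-\log T+o(1).
\]
Hence the constant is $c_0$.

For a compactly supported probability measure $\nu$ of finite energy, positivity of logarithmic energy gives $\iint G\,d(\nu-\mu)\,d(\nu-\mu)\le0$. This says that $\iint G\,d\nu\,d\nu\le c_0$. The lemma follows by taking weak limits of the counting measures, since $G$ is upper semicontinuous.
\end{proof}

We put
\[
\kappa=1.12,\qquad I(t)=\kappa t\log(\pi t/\kappa)-t^2\log4 .
\]

\begin{proposition}\label{prop:arch}
We have
\[
\limsup_{D\to\infty}\frac{\log|\Delta_D|}{D^2}\le I\bigl(m+\tfrac1{10}\bigr)+(m-1)I\bigl(\tfrac1{10}\bigr)+2mI\bigl(\tfrac1{100}\bigr)+\frac{m\kappa^2c_0}2 .
\]
\end{proposition}

\begin{proof}
Put $a=D/10$, $b=D/100$ and $K=D+a+2b=\kappa D$. For $\Psi$ holomorphic on $|q|<1$, write $e_n(\Psi)=16^{-n}[q^n]\Psi$. By Cauchy's formula, $e_n(\Psi)$ is the integral of $y^{K-1}\Psi$ over the horocycle $y=h$ against a measure of total variation $16^{-n}e^{\pi nh}h^{1-K}$.

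Fix $\varepsilon>0$ and choose $h=K/(\pi\max(n,\varepsilon D))$. The product of the total variations for $0\le n<tD$ is then
\begin{equation}\label{eq:variation}
\exp\bigl((I(t)+O(\varepsilon)+o(1))D^2\bigr).
\end{equation}
For $n=O(D)$ these horocycles stay in a compact set. We suppress the error terms of \eqref{eq:variation} in the rest of the proof, and let $\varepsilon\to0$ at the end.

Put $\Phi=\lambda^a(1-\lambda)^b\theta_3^{4(K-1)}$. If $g\in V_D$ has leading term $cx^n$, then $\Phi g(\lambda)$ has leading term $c(16q)^{n+a}$. Computing in a basis of $V_D$ with distinct orders of vanishing, we obtain
\[
\Delta_D=\det\bigl(e_{n_k+a}(\Phi\lambda^jf_i(\lambda))\bigr).
\]
Write each row as an integral, and apply the Laplace expansion to the $m$ blocks of $D$ columns. There are $e^{O(D)}$ terms, and the functions $f_i(\lambda)$ are bounded on the horocycles. Therefore
\begin{equation}\label{eq:laplace}
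\log|\Delta_D|\le\bigl(I(m+\tfrac1{10})-I(\tfrac1{10})\bigr)D^2+m\log\sup\mathcal V,
\end{equation}
where, for points $\tau_1,\dots,\tau_D$ on the horocycles and $\lambda_k=\lambda(\tau_k)$,
\[
\mathcal V=\prod_{k<l}|\lambda_k-\lambda_l|\,\prod_k|\lambda_k|^a|1-\lambda_k|^b\,w(\tau_k)^{K-1}.
\]

Now consider the modular forms $\Psi=P(\lambda)\theta_3^{4(K-1)}$ with $\deg P<K$. Up to sign, their expansions at the cusps $\lambda=1$ and $\lambda=\infty$ are obtained by replacing $P(x)$ with $P(1-x)$ and $x^{K-1}P(1/x)$. We take the following $K$ linear forms in $\Psi$:
\begin{itemize}
\item the values of $y^{K-1}\Psi$ at $\tau_1,\dots,\tau_D$;
\item the coefficients $e_n$ with $n<a$ at the cusp $\lambda=0$;
\item the coefficients $e_n$ with $n<b$ at each of the other two cusps.
\end{itemize}
At each cusp, the $e_n$ are related to the Taylor coefficients of the corresponding polynomial by a triangular matrix with diagonal entries $\pm1$. The determinant of these $K$ forms on the monomials is thus a confluent Vandermonde determinant, of absolute value $\mathcal V$.

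Write the $a+2b$ coefficients as integrals. The integrand is a determinant of values at $K$ points, whose absolute value is $\exp\sum_{i<j}G(\tau_i,\tau_j)$. By \eqref{eq:variation} and Lemma \ref{lem:energy},
\[
\log\mathcal V\le\bigl(I(\tfrac1{10})+2I(\tfrac1{100})+\kappa^2c_0/2\bigr)D^2 .
\]
Together with \eqref{eq:laplace}, this proves the proposition.
\end{proof}

\section{Divisibility of $\Delta_D$ by prime powers}\label{sec:padic}

We use the operators
\[
T_k=\frac{x^k(1-x)^k\partial^k}{k!}=(1-x)^k\binom{x\partial}{k}.
\]
The $n$-th coefficient of $T_kg$ is an integral combination of the coefficients of $g$ of index at most $n$. On the other hand, $k!\,T_k$ is a product of the operators $\delta-i(1-2x)$ with $0\le i<k$. By admissibility and regularity at $\infty$, there is a constant $C$ such that $T_kf_i\in V_{k+C}$ for all $i$ and $k$.

For a large prime $\ell$, let $\rho_\ell$ be the rank of the $\ell$-curvature $\partial^\ell$ on the reduction of $W$. Put
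\[
\rho(W)=\liminf_{X\to\infty}\frac1X\sum_{\ell\le X}\rho_\ell\log\ell .
\]
If $M$ is a residue matrix of $W$, the $\ell$-curvature has leading coefficient $M^\ell-M$ at that point. The eigenvalues of $M$ are rational, so for large $\ell$ this is minus the nilpotent part of $M$. Consequently,
\begin{equation}\label{eq:jordan}
\rho(W)\ge\operatorname{rank}(U-1)
\end{equation}
for the unipotent part $U$ of any local monodromy of $W$.

Define
\[
B(m)=2m^2-5+2I\bigl(m+\tfrac1{10}\bigr)+2(m-1)I\bigl(\tfrac1{10}\bigr)+4mI\bigl(\tfrac1{100}\bigr)+m\kappa^2c_0 .
\]
The appendix gives
\begin{equation}\label{eq:B}
B(7)<5.12,\qquad B(8)<2.64,\qquad B(m)<0\quad(m\ge9).
\end{equation}

\begin{proposition}\label{prop:ineq}
Suppose that $v_p(\Delta_D)\log p\ge(g_p/2-o(1))D^2$ for the primes $p$ in a fixed finite set. Then
\[
\sum_pg_p+\rho(W)\le B(m).
\]
In particular, $\HH$ has rank at most $8$.
\end{proposition}

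\begin{proof}
Every entry $z$ of $\Delta_D$ satisfies $v_p(z)\log p\ge-O(\log D)$. Hence the primes $p\le D^{2/3}$ outside the given set contribute at least $-o(D^2)$ to the sum $\sum_pv_p(\Delta_D)\log p$.

Let $\ell>D^{2/3}$, and write $t_+=\max(t,0)$. All entries have $v_\ell\ge-2$, and at most $(mD-\ell+O(1))_+$ rows contain a non-integral entry. The $D$ columns $x^j$ are integral, and the $D$ columns $x^jL$ have $v_\ell\ge-1$.

Choose $\rho_\ell$ indices $i>5$ for which the elements $\partial^\ell f_i$ are independent over $\mathbb F_\ell(x)$ in the reduction of $W$. The elements
\[
x^j\,\ell\,T_\ell f_i\in V_D\qquad(0\le j<D-\ell-C)
\]
have $\ell$-integral coordinates. Since $\ell T_\ell\equiv-x^\ell(1-x)^\ell\partial^\ell$, their reductions are independent modulo $\HH_0$. We may therefore use them in place of the same number of columns with $i>5$, without changing $v_\ell(\Delta_D)$. As power series they give entries with $v_\ell\ge-1$.

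In each term of the determinant, count first the factors with $v_\ell\le-1$ and then those with $v_\ell=-2$. For $\ell\le mD+O(1)$ we obtain
\begin{align*}
-v_\ell(\Delta_D)\le{}&\min\bigl(mD-\ell,(m-1)D\bigr)+\min\bigl(mD-\ell,(m-2)D\bigr)\\
&-\rho_\ell(D-\ell)_++O(1).
\end{align*}
Larger primes do not divide the denominator. By the prime number theorem and partial summation,
\[
\log|\Delta_D|=\sum_pv_p(\Delta_D)\log p\ge\Bigl(\sum_pg_p+\rho(W)+5-2m^2-o(1)\Bigr)\frac{D^2}2 .
\]
Comparison with Proposition \ref{prop:arch} proves the inequality. The last assertion follows from \eqref{eq:B} with $\NN=\HH$.
\end{proof}

For $e\in\Q/\Z$ whose order has $p$-part $p^v$, put
\[
\omega_p(e)=\begin{cases}\bigl(v+\frac1{p-1}\bigr)\log p&(v\ge1),\\0&(v=0).\end{cases}
\]
Every non-zero value of $\omega_p$ is at least $\log4$. If $e$ is a rational number which is not $p$-integral, then
\begin{equation}\label{eq:binom}
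v_p\binom ek\log p=-k\,\omega_p(e)+O(\log(k+2)).
\end{equation}
We define
\[
\Omega(W)=\sum_p\ \max_{s\in\{0,\infty\}}\ \sum_e\omega_p(e),
\]
where $e$ runs over the exponents of $W$ at $s$, counted with multiplicity.

\begin{proposition}\label{prop:exponents}
We have $\Omega(W)+\rho(W)\le B(m)-\log4$.
\end{proposition}

\begin{proof}
Take a split basis, and fix $p$ and $s\in\{0,\infty\}$. We construct a new basis of $V_D$ whose columns still have entries of valuation at least $-O(\log D)$. The denominator of the transition determinant then gives a lower bound for $v_p(\Delta_D)$.

Let $M$ be the matrix of $x\partial$ on the fibre at $s$ of the lattice of $W$. This fibre is spanned by the images of the $f_i$ $(i>5)$ if $s=0$, and of the $x^{t_i}f_i$ if $s=\infty$. Let $Z$ be the sum of the generalized eigenspaces of $M$ for the eigenvalues which are not $p$-integral. Choose rational combinations $h_1,\dots,h_t$ of these spanning elements whose images form a basis of $Z$. For a large constant $C'$ and $0\le k\le D-C'$, consider the following elements of $V_D$:
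\[
x^{D-C'-k}\,T_kh_i\quad\text{if }s=0,\qquad\qquad T_kh_i\quad\text{if }s=\infty .
\]
The leading terms at $s$ of their images in $W$ are, respectively,
\[
x^{D-C'-k}\binom Mkh_i\qquad\text{and}\qquad(-x)^k\binom Mkh_i .
\]
We may thus use them in place of the corresponding monomial multiples of the $h_i$. This change of basis is block triangular. Up to a factor with $p$-adic valuation $O(D)$, its determinant is $\prod_k\prod_e\binom ek$, where $e$ runs over the eigenvalues on $Z$. By \eqref{eq:binom}, the hypothesis of Proposition \ref{prop:ineq} holds with $g_p=\sum_e\omega_p(e)$.

The columns belonging to $\HH_0$ have not been changed so far. For $p=2$ we also replace $x^kJ$ by
\[
x^k\binom{(x-1)\partial}{k}J=(-1)^kT_kJ\qquad(0\le k<D).
\]
Since $(x-1)\partial J=-J/2-L/x$, this element equals $\binom{-1/2}kx^kJ+P+QL$ with $\deg P,\deg Q\le k$. Hence $g_2$ increases by $\omega_2(1/2)=\log4$.
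\end{proof}

In one situation the differential equation yields twice the contribution $\Omega(W)$.

\begin{proposition}\label{prop:special}
Let $b\in\Q\setminus\frac12\Z$ and $r\in\Q$. No $f\in\HH\setminus\HH_0$ is a power series satisfying
\[
(x-1)\partial f=bf-r(1-x)L/x .
\]
\end{proposition}

\begin{proof}
Suppose that $f$ exists. Then $(x-1)\partial(\sigma f)=-b\,\sigma f+rL/x$. The images of $f$ and $\sigma f$ generate non-isomorphic connections of rank one in $\HH/\HH_0$. So $f_6=f$ and $f_7=\sigma f$ give an admissible basis with $m=7$. Let $p$ be a prime dividing the denominator of $b$.

Let $U_j$ be the space of power series of the form $x^{-j}(P+QL)$ with $\deg P,\deg Q\le j$. The operator $(x-1)\partial$ maps $U_j$ into $U_{j+1}$. It follows that
\[
h_j=\binom bj^{-1}\binom{(x-1)\partial}{j}f=\binom bj^{-1}\frac{(x-1)^j\partial^jf}{j!}
\]
satisfies $h_j-f\in U_j$. Write
\[
f=\sum_{j=0}^{2D-1}(h_j-h_{j+1})+h_{2D},
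\]
and number these terms from $0$ to $2D$. By \eqref{eq:binom}, the coefficients $z$ of index $O(D)$ in the $j$-th term satisfy $v_p(z)\log p\ge j\omega_p(b)-O(\log D)$. Decompose $\sigma f$ in the same way, and expand the last $2D$ columns of $\Delta_D$ by multilinearity.

For $j<2D$ and $i<D$, the product of $x^i$ with a term of index at most $j$ lies in
\[
\{x^{-j-1}(P+QL):\deg P,\deg Q\le D+j\}\cap\Q[\![x]\!].
\]
This space has dimension $2D+j+1$, and it contains the $2D$ columns $x^i$ and $x^iL$. So a non-zero determinant in the expansion uses at most $j+1$ terms of index at most $j$. The sum of its indices is therefore at least $0+1+\dots+(2D-1)$. We may take
\[
g_p=4\omega_p(b)\ge4\log4>5.5>B(7),
\]
which contradicts Proposition \ref{prop:ineq}.
\end{proof}

\begin{remark}
The constant term of a $p$-adically convergent solution of this equation is essentially a $p$-adic Hurwitz zeta value at $2$. Proposition \ref{prop:special} is thus closely related to the irrationality theorems of Calegari \cite{Cal} and Beukers \cite{Beu}.
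\end{remark}

\section{Congruences for extensions of rank one}\label{sec:rankone}

For an $\ell$-integral rational number $a$, let $\langle a\rangle\in\{0,\dots,\ell-1\}$ be its residue modulo $\ell$. We begin with the series of the type \eqref{eq:example}.

\begin{lemma}\label{lem:harmonic}
Let $a\in\Q\setminus\Z$ and $r\in\Q$, and put
\[
\varphi_{a,r}=\sum_{n\ge0}\frac{H_n-r}{n-a}\,x^n .
\]
\begin{enumerate}
\item We have $\varphi_{a,r}\in\HH$ if and only if, for all large primes $\ell$, the digits of the $\ell$-adic expansion $a=\sum_{e\ge0}a_e\ell^e$ satisfy
\begin{equation}\label{eq:digits}
H_{a_0}\equiv r,\qquad H_{a_e}\equiv0\quad(e\ge1)\pmod\ell .
\end{equation}
\item The series $\varphi_{a,r}$ never belongs to $\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Analytic continuation is automatic, since
\begin{equation}\label{eq:phi}
(x\partial-a)\varphi_{a,r}=-(L+r)/(1-x).
\end{equation}
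For a fixed prime $p$ we have $v_p(n-a)\le v_p(d_n)+O(1)$. So finitely many primes can be absorbed into the constant $A$.

Let $N$ be the denominator of $a$, and let $\ell$ be large. Each digit is of the form $j\ell/N+O(1)$ with $0<j<N$. Let $\ell^e\le n<\ell^{e+1}$, where we also allow $n=0$ when $e=0$. Then $v_\ell(H_n-r)\ge-e$. Also $v_\ell(n-a)\le e$, except when $n=\sum_{i\le e}a_i\ell^i$.

For this exceptional $n$ we have $v_\ell(n-a)=e+1$ and $v_\ell(d_{n+c})=e$. The required bound is thus $v_\ell(H_n-r)\ge1-e$. Since $\ell^eH_n\equiv H_{a_e}\pmod\ell$, this is \eqref{eq:digits}.

(2) First, $\varphi_{a,r}\notin\HH_0$. Otherwise we substitute $\sum_{i\le5}Q_if_i$ into \eqref{eq:phi}. As $a\notin\Z$, the coefficients of $J$, $\Li_2$ and $L^2$ must vanish. The coefficient $Q\in R$ of $L$ must then satisfy $(x\partial-a)Q=-1/(1-x)$, which is impossible at $x=1$.

Suppose that $\varphi_{a,r}\in\HH$. The digits of $-1-a$ are $\ell-1-a_e$, and $H_{\ell-1-k}\equiv H_k\pmod\ell$. By (1), we also have $\varphi_{-1-a,r}\in\HH$. These two series and their images under $\sigma$ give subconnections of $\HH/\HH_0$ isomorphic to
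\[
Rx^{a},\quad Rx^{-a},\quad Rx^a(1-x)^{-a},\quad Rx^{-a}(1-x)^a .
\]
If $2a\notin\Z$, these are pairwise non-isomorphic. Then $\HH$ has rank at least $9$, contrary to Proposition \ref{prop:ineq}.

If $2a\in\Z$, then \eqref{eq:digits} gives $H_{(\ell-1)/2}\equiv0$ for all large $\ell$. Write $q_\ell(t)=(t^{\ell-1}-1)/\ell$. The classical congruences (see \cite{Leh})
\begin{equation}\label{eq:lehmer}
H_{\lfloor\ell/2\rfloor}\equiv-2q_\ell(2),\quad H_{\lfloor\ell/3\rfloor}\equiv-\tfrac32q_\ell(3),\quad H_{\lfloor\ell/4\rfloor}\equiv-3q_\ell(2)\pmod\ell
\end{equation}
show that $H_{\lfloor\ell/4\rfloor}\equiv0$. Every digit of $-1/4$ is $\lfloor\ell/4\rfloor$ or $\ell-1-\lfloor\ell/4\rfloor$. Hence $\varphi_{-1/4,0}\in\HH$, and this has just been excluded.
\end{proof}

\begin{proposition}\label{prop:rankone}
$\HH/\HH_0$ has no subconnection of rank one.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:conn}, such a subconnection is isomorphic to $Rx^a(1-x)^b$ with $a,b\in\Q$. Applying $\sigma$ replaces $b$ by $-a-b$, so we may assume that $b\in\Z$ whenever $a+b\in\Z$. We may also assume that $0\le a<1$ and $-1<b\le0$. There is then an $f\in\HH\setminus\HH_0$ such that $\varphi=(1-x)^{-b}f$ satisfies
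\[
(x\partial-a)\varphi\in(1-x)^{-b}\HH_0 .
\]
We are free to add elements of $\HH_0$ to $f$.

\smallskip
\emph{Step 1: a normal form.} For $t\in\Q/\Z$, define a set of representatives by
\[
S(t)=\begin{cases}\{\text{the representative of $t$ in }(-1,0)\}&(t\ne0),\\ \{1\}&(t=0,\ a\ne0),\\ \{0,1\}&(t=0,\ a=0).\end{cases}
\]
The cokernel of $x\partial-a$ on $(1-x)^{-t}R$ is spanned by the $(1-x)^{-\beta}$ with $\beta\in S(t)$. Indeed, poles at $0$ can be removed because $a\ge0$. The remaining terms are reduced by means of
\[
(x\partial-a)(1-x)^{-\beta}=\beta(1-x)^{-\beta-1}-(a+\beta)(1-x)^{-\beta}.
\]
We apply this successively to the coefficients of $J,\Li_2,L^2,L,1$, and arrange that
\begin{equation}\label{eq:normal}
\begin{split}
(x\partial-a)\varphi={}&\sum_{\beta\in S(b)}(1-x)^{-\beta}\bigl(r_{0\beta}+r_{1\beta}L+r_{2\beta}L^2+r_{3\beta}\Li_2\bigr)\\
&+\sum_{\beta\in S(b+1/2)}r_{4\beta}(1-x)^{-\beta}F
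\end{split}
\end{equation}
with rational numbers $r_{i\beta}$. Write this series as $\sum c_nx^n$. Fix an integer $K$. Condition (1) for $f$ implies that, for all large $\ell$,
\begin{equation}\label{eq:cn}
v_\ell(c_{\langle a\rangle})\ge1,\qquad v_\ell(c_{\langle a\rangle+j\ell})\ge-1\quad(0\le j<K).
\end{equation}

For each $\beta$ occurring in \eqref{eq:normal}, there are infinitely many $\ell$ with $\langle a\rangle\le\langle-\beta\rangle$. This is clear if $a=0$, if $\beta=1$, or if $\beta=-a$. Otherwise $a$ and $-\beta$ are distinct numbers in $(0,1)$, with a common denominator $N$, say. Their residues then appear in opposite orders for $\ell\equiv1$ and $\ell\equiv-1\pmod N$, so both strict inequalities occur infinitely often.

\smallskip
\emph{Step 2: the coefficients $r_{2\beta},r_{3\beta},r_{4\beta}$ vanish.} Put $\beta^*=(\beta+\langle-\beta\rangle)/\ell$. This takes only finitely many values as $\ell$ varies. Lucas' theorem gives
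\begin{equation}\label{eq:lucas}
(1-x)^{-\beta}\equiv(1-x)^{\langle-\beta\rangle}(1-x^\ell)^{-\beta^*}\pmod\ell .
\end{equation}
Modulo $(\ell,x^{K\ell})$ we have
\[
\ell L\equiv L(x^\ell),\qquad \ell^2\Li_2\equiv\Li_2(x^\ell),\qquad \ell^2F\equiv F(x^\ell).
\]
The last congruence follows from $x\partial F=(1-x)^{-1/2}L$ and \eqref{eq:lucas} with $\beta=\beta^*=1/2$.

Multiply \eqref{eq:normal} by $\ell^2$ and extract the coefficients of index $\langle a\rangle+j\ell$. By \eqref{eq:cn},
\begin{multline*}
\sum_{\beta\in S(b)}\binom{\langle-\beta\rangle}{\langle a\rangle}(1-x)^{-\beta^*}(r_{2\beta}L^2+r_{3\beta}\Li_2)\\
+\sum_{\beta\in S(b+1/2)}\binom{\langle-\beta\rangle}{\langle a\rangle}r_{4\beta}(1-x)^{-\beta^*}F\equiv0\pmod{\ell,x^K}.
\end{multline*}
We have $0^*=0$ and $1^*=1$, and the values of $\beta^*$ in the two sums differ by $1/2$ modulo $\Z$. So the series that appear are linearly independent over $\Q$, by the independence of $L^2,\Li_2,J$ over $\Q(x)$. For a sufficiently large fixed $K$, they remain independent modulo $(\ell,x^K)$ for all large $\ell$. By Step 1, each binomial coefficient is an $\ell$-adic unit for infinitely many $\ell$. Hence $r_{2\beta}=r_{3\beta}=r_{4\beta}=0$.

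\smallskip
\emph{Step 3: the case $a\ne0$.} Here $S(b)$ has a single element $\beta$, which we omit from the subscripts. Then
\[
c_n=\Bigl(r_0-r_1\frac{d}{d\beta}\Bigr)\frac{\beta(\beta+1)\cdots(\beta+n-1)}{n!}.
\]
We have $(r_0,r_1)\ne(0,0)$, because $\varphi\ne0$.

Suppose that $b\notin\Z$, so that also $a+b\notin\Z$. If $\langle-\beta\rangle<\langle a\rangle$, exactly one factor in the product for $n=\langle a\rangle$ is divisible by $\ell$. So \eqref{eq:cn} forces $r_1=0$. The primes with the opposite inequality then force $r_0=0$, a contradiction.

If $b=0$, then $c_n=r_0-r_1H_n$, and $r_1\ne0$ by \eqref{eq:cn}. Thus $f$ is a non-zero multiple of $\varphi_{a,r_0/r_1}$, contrary to Lemma \ref{lem:harmonic}.

\smallskip
\emph{Step 4: the case $a=0$.} Now $\varphi$ is a power series and $c_0=0$.

If $b=0$, then $x\partial f$ is a linear combination of $x/(1-x)$, $L$ and $L/(1-x)$. These are the images under $x\partial$ of $-L$, $-\Li_2$ and $-\Li_2-L^2/2$. So $f\in\HH_0$, a contradiction.

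If $b\ne0$, then $x\partial\varphi=r_1(1-x)^{-b}L$. Equivalently,
\[
(x-1)\partial f=bf-r_1(1-x)L/x .
\]
Proposition \ref{prop:special} leaves only $b=-1/2$. In that case $f-r_1J$ is a constant multiple of $(1-x)^{-1/2}$. The latter series violates condition (1) at the prime $2$. Hence $f=r_1J\in\HH_0$, again a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We need one more estimate, for connections of rank two. We write $\omega(e)=\sum_p\omega_p(e)$; its smallest values are listed in the appendix.

\begin{lemma}\label{lem:ranktwo}
Let $W$ be a regular connection of rank two with rational exponents and irreducible monodromy. If $W$ has the same exponents at $1$ and at $\infty$ modulo $\Z$, then
\[
\Omega(W)+\rho(W)>3.74 .
\]
\end{lemma}

\begin{proof}
Let $(\beta_1,\beta_2)$ be the exponents at $0$, and $(\alpha_1,\alpha_2)$ those at $1$ and $\infty$, as elements of $\Q/\Z$. Then $\beta_1+\beta_2+2\alpha_1+2\alpha_2=0$. Irreducibility implies that no local monodromy is scalar and that no sum $\beta_i+\alpha_j+\alpha_k$ vanishes. With
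\[
c=\beta_1+\alpha_1+\alpha_2,\qquad d=\alpha_1-\alpha_2,
\]
we therefore have $c\ne\pm d$.

If both pairs had a zero entry, we would have $c=\pm d$. So at least one pair has two non-zero entries, and $\Omega(W)\ge\log16$. If the two entries of some pair coincide, the local monodromy there is not semisimple. Then \eqref{eq:jordan} gives
\[
\Omega(W)+\rho(W)\ge\log16+1>3.77 .
\]

We may thus assume that each pair has distinct entries and that $\Omega(W)\le3.74$. Let $N$ be the least common denominator of the exponents. For $p\mid N$, let $\nu_p\in\{1,2\}$ be the largest number of entries with non-zero $p$-component in one pair. Since $3\log4>3.74$, we have $\sum_p\nu_p\le2$.

\smallskip
\textbf{Case of two prime factors.} Here $\nu_p=1$ for both primes. The $p$-components then satisfy $c_p=\pm d_p$, and the order of $d_p$ is the $p$-part of $N$. As $c\ne\pm d$, we must have $2d_p\ne0$ for both primes. So $N=N_1N_2$ with coprime prime powers $N_i\ge3$, and
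\[
\Omega(W)\ge\omega(1/N_1)+\omega(1/N_2).
\]
This leaves $N=12$ with $\Omega(W)>3.72$, and $N=15$ with $\Omega(W)>3.65$.

\smallskip
\textbf{Case of one prime factor.} In any pair with two non-zero entries, the orders of the entries must be $\{3,3\}$ or $\{2,4\}$.

If the orders are $\{3,3\}$, the pair is $\{1/3,2/3\}$. The other pair has sum zero and distinct entries, so it is $\{1/3,2/3\}$ as well. This gives $c=\pm d$, which is excluded.

If $(\alpha_1,\alpha_2)$ has orders $\{2,4\}$, then $\beta_1+\beta_2=1/2$. A pair of orders $\{2,4\}$ has a sum of order $4$, so $\{\beta_1,\beta_2\}=\{0,1/2\}$. Both $c$ and $d$ then have order $4$, and again $c=\pm d$.

Hence $(\beta_1,\beta_2)$ has orders $\{2,4\}$, and $\alpha_1+\alpha_2$ has order $8$. One $\alpha_j$ must then vanish. So $N=8$ and $\Omega(W)>3.46$.

\smallskip
In each of the remaining cases $N=8,12,15$, the element $d$ has order $N$. The projective monodromy group is generated by two elements of order $N>5$ and is not cyclic. By the classification of finite subgroups of $PGL_2(\C)$, it is infinite.

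Now $W$ is a twist of a hypergeometric connection by a rank one connection with rational exponents. By (K4), its $\ell$-curvature is non-zero for all large $\ell$ in at least two reduced classes modulo $N$. Thus $\rho(W)\ge1/2$ for $N=8,12$, and $\rho(W)\ge1/4$ for $N=15$. In all three cases $\Omega(W)+\rho(W)>3.9$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\HH\ne\HH_0$. Let $W$ be a simple subconnection of $\HH/\HH_0$, and let $\NN$ be its inverse image in $\HH$. By Proposition \ref{prop:ineq}, $\HH/\HH_0$ has rank at most $3$. By Proposition \ref{prop:rankone}, $W$ has rank $2$ or $3$.

The connection $W$ is absolutely simple. Otherwise, its rank being prime, it would split over $\overline\Q$ into connections of rank one. These have rational exponents and are thus defined over $\Q$, so one of them would embed into $W$ over $\Q$. Since $W$ is regular, it follows that its monodromy is irreducible.

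Suppose that $W$ has rank $3$. Then $m=8$, and Proposition \ref{prop:exponents} and \eqref{eq:B} give
\[
\Omega(W)+\rho(W)<2.64-\log4<1.26<\log4 .
\]
Hence all exponents at $0$ and $\infty$ are integers, and the monodromies at these points are unipotent. By \eqref{eq:jordan}, each of them fixes a subspace of dimension at least $2$. They thus have a common non-zero fixed vector. They also generate the monodromy group, which contradicts irreducibility.

Suppose that $W$ has rank $2$. Then $\sigma W=W$, since otherwise $W\oplus\sigma W$ would have rank $4$. So the exponents at $1$ and $\infty$ agree. With $m=7$, Proposition \ref{prop:exponents} and \eqref{eq:B} give
\[
\Omega(W)+\rho(W)<5.12-\log4<3.74 ,
\]
which contradicts Lemma \ref{lem:ranktwo}.
\end{proof}

\section{Further directions}\label{sec:further}

The following statement was established in the course of the proof. Silverman \cite{Sil} derived the corresponding assertion for all bases from the $abc$ conjecture.

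\begin{corollary}\label{cor:wief}
For $t=2$ and $t=3$, there are infinitely many primes $\ell$ such that $t^{\ell-1}\not\equiv1\pmod{\ell^2}$.
\end{corollary}

\begin{proof}
Every $\ell$-adic digit of $-1/t$ is $\lfloor\ell/t\rfloor$ or $\ell-1-\lfloor\ell/t\rfloor$. If the assertion failed, \eqref{eq:lehmer} would give \eqref{eq:digits} for $(a,r)=(-1/t,0)$. This contradicts Lemma \ref{lem:harmonic}.
\end{proof}

The argument of Proposition \ref{prop:exponents} uses only the exponents at a single point. It therefore also applies to connections with more singularities, such as those occurring in irrationality proofs.

\begin{question}
What replaces Theorem \ref{thm:main} if condition (2) is imposed only on paths in $\C\setminus\{0,1,2\}$? The point $2$ is the second fixed point of $\sigma$, so the symmetry used above remains available.
\end{question}

\appendix
\section{Numerical values}

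We use $\gamma=0.5772157$ and $\zeta'(2)/\zeta(2)=-0.5699610$, both rounded. Then
\[
2I(\tfrac1{10})=-0.312471,\qquad 2I(\tfrac1{100})=-0.080330,\qquad \kappa^2c_0=1.043981,
\]
and we obtain the following values.
\[
\begin{array}{|c|ccc|}\hline
m&7&8&9\\\hline
2I(m+\frac1{10})&-92.1894&-125.2410&-163.5605\\
B(m)&5.1190&2.6383&-1.1104\\\hline
\end{array}
\]
Moreover $B'(9)<-4$, and $B''(m)=4-4\log4+2\kappa/(m+\frac1{10})<0$ for $m\ge9$. This proves \eqref{eq:B}.

The values of $\omega$ used in Lemma \ref{lem:ranktwo} are as follows.
\[
\begin{array}{|c|ccccccc|}\hline
N&2&3&4&5&7&8&9\\\hline
\omega(1/N)&1.3863&1.6479&2.0794&2.0118&2.2702&2.7726&2.7465\\\hline
\end{array}
\]
For prime powers $N\ge11$ we have $\omega(1/N)>\log11>2.39$.

\end{document}
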